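\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\cay}{\mathcal{C}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Sharp concentration for the spectrum of a sum of\\ randomly rotated matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ and $B$ be hermitian matrices of order $n$, let $U$ be Haar distributed on the unitary group, and let $F_H$ be the empirical distribution function of $H=A+UBU^*$. Chatterjee showed that $\var(F_H(x))\le \kappa n^{-1}\log n$ for a universal $\kappa$, and left the correct order open. Later improvements require regularity of the spectra. We settle the problem with no assumption on $A$, $B$ or $x$. (a) The largest possible variance is $(1+o(1))\log n/(2\pi^2n^2)$. (b) We prove a tail bound for the difference between $F_H(x)$ and the distribution function of the free convolution, whose exponent $\pi^2n^2t^2/\log(1/t)$ is sharp, constant included, throughout the range of moderate deviations. (c) As a consequence, the Kolmogorov distance in Voiculescu's theorem is at most $(1+o(1))\log n/(\pi n)$ with high probability, uniformly in $A$ and $B$.
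\end{abstract}

\section{Introduction}\label{intro}
If we know the eigenvalues of two hermitian matrices, and their eigenvectors are in random relative position, how accurately can we count the eigenvalues of the sum that lie below a given level?

To fix notation, let $A$ and $B$ be hermitian matrices of order $n$, with empirical spectral measures $\mu_A$ and $\mu_B$. Let $U$ be a Haar distributed unitary matrix and put
\[
H=A+UBU^*.
\]
Rotating $A$ independently as well would not change the law of the spectrum. Let $F_H(x)$ be the fraction of the eigenvalues of $H$ that are $\le x$, and let $F$ be the distribution function of the free convolution $\mu_A\boxplus\mu_B$. By the work of Voiculescu \cite{voi91}, $F_H$ approximates $F$ when $n$ is large. The final theorem of Chatterjee's thesis \cite{thesis}, published in \cite{cha07}, states that
\begin{equation}\label{old}
\var(F_H(x))\le \frac{\kappa\log n}{n},\qquad
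\pp\{|F_H(x)-\ee F_H(x)|\ge t\}\le 2\exp\Bigl(-\frac{nt^2}{2\kappa\log n}\Bigr),
\end{equation}
where $\kappa$ does not depend on $n$, $A$, $B$ or $x$. The thesis leaves open whether this is the right order, even up to the logarithm. We shall see that it is off by a factor of $n$, and we shall find the optimal bounds with the same uniformity.

\subsection{Summary of results}
Throughout, $C$ and $c$ denote positive universal constants that may change from line to line, and constants implied by $O(\cdot)$ are universal. Our main result is the following.

\begin{thm}\label{main}
For all $n$, $A$, $B$, all $x\in\rr$ and all $t\in(0,1]$,
\[
\pp\{|F_H(x)-F(x)|\ge t\}\le C\exp\Bigl(-\frac{\pi^2n^2t^2}{\ell+C\sqrt{\ell}}\Bigr),\qquad\text{where }\ell=\log(e/t).
\]
\end{thm}

The next two theorems identify the worst case. The suprema are over all $x\in\rr$ and all hermitian $A$ and $B$ of order $n$.

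\begin{thm}\label{variance}
For $n\ge3$,
\[
\sup\sqrt{\var(nF_H(x))}=\sqrt{\frac{\log n}{2\pi^2}}+O\bigl(\sqrt{\log\log n}\bigr),\qquad
\sup|\ee F_H(x)-F(x)|\le \frac{C\sqrt{\log\log n}}{n}.
\]
\end{thm}

\begin{thm}\label{sharp}
If $t_n\to0$ and $nt_n/\sqrt{\log n}\to\infty$, then
\[
\sup\pp\{|F_H(x)-F(x)|\ge t_n\}=\exp\Bigl(-(1+o(1))\frac{\pi^2n^2t_n^2}{\log(1/t_n)}\Bigr).
\]
\end{thm}

A union bound then gives a rate in Voiculescu's theorem that holds for all spectra.

\begin{cor}\label{kolm}
For all $n\ge2$, $A$ and $B$,
\[
\pp\Bigl\{\|F_H-F\|_\infty>\frac{\log n+C\sqrt{\log n}}{\pi n}\Bigr\}\le Ce^{-\sqrt{\log n}}.
\]
\end{cor}

\noindent{\bf Remarks.} In the format of \eqref{old}, our results give
\[
\pp\{|F_H(x)-\ee F_H(x)|\ge t\}\le 2\exp\bigl(-cn^2t^2/\log(e/t)\bigr),\qquad 0<t\le 1.
\]
Indeed, for small $c$ this is trivial unless $t$ is at least twice the bias, and then we may use Theorem \ref{main} at $t/2$.

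Products are covered too. If $A$ is positive definite, then $A^{1/2}UBU^*A^{1/2}-x$ is congruent to $UBU^*-xA^{-1}$. Sylvester's law of inertia holds both for matrices and in finite von Neumann algebras. So Theorem \ref{main} and Corollary \ref{kolm} hold for $A^{1/2}UBU^*A^{1/2}$, with $\mu_A\boxtimes\mu_B$ in place of $\mu_A\boxplus\mu_B$.
\medskip

Section \ref{review} reviews earlier work. Section \ref{theory} contains the general tool, a martingale approximation for the argument of the determinant of a randomly rotated contraction. In Section \ref{application} we shall deduce all the upper bounds from it, and in Section \ref{example} we shall work out the example that gives the lower bounds.

Some things are left undone. We treat only the unitary group. We do not know whether the factors $\sqrt{\log\log n}$ in Theorem \ref{variance} can be removed. Finally, when $t$ stays bounded away from zero, Theorem \ref{main} gives the speed $n^2$ but makes no claim about the best constant.

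\section{Review of existing literature}\label{review}
\subsection{Concentration and rates of convergence}
The proof of \eqref{old} combines exchangeable pairs with the fact that a perturbation of rank one moves $F_H$ by at most $1/n$. Using the same fact in the martingale method of Milman and Schechtman \cite{ms86} removes the logarithm, but the fluctuation scale remains $n^{-1/2}$. We know of no earlier bound that improves on this scale for arbitrary $A$, $B$ and $x$.

Much more is known under assumptions. Kargin \cite{kar12} proved
\[
\pp\{\|F_H-F\|_\infty>t\}\le\exp\bigl(-c_2t^2n^2(\log n)^{-\varepsilon}\bigr)\quad\text{for } n\ge\exp\bigl((c_1/t)^{4/\varepsilon}\bigr),
\]
when $\mu_A\boxplus\mu_B$ has a bounded density. Here $c_1,c_2$ depend on $\varepsilon$, the density bound and the norms of $A$ and $B$. He also suggested that the assumption might be dispensable. For bounded matrices, Meckes and Meckes \cite{mm13} obtained concentration at the scale $n^{-2/3}$ in the Wasserstein distance.

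The closest results to ours are due to Bao, Erd\H{o}s and Schnelli. They proved the rate $n^{-1+\varepsilon}$ for intervals in the regular bulk \cite{bes17}. They extended it to $\|F_H-F\|_\infty$ in \cite{bes20}, when $\mu_A$ and $\mu_B$ are close to fixed densities, each supported on one interval with power law behavior at its ends. Corollary \ref{kolm} removes these assumptions and replaces $n^\varepsilon$ by a logarithm. Their results also cover resolvent entries and the orthogonal group, which ours do not.

Our constants are those of the classical ensembles. See Keating and Snaith \cite{ks00} for the variance and Hughes, Keating and O'Connell \cite{hko01} for moderate deviations in the circular ensemble, and \cite{cflw21,dl25} for the constant $1/\pi$ in the gaussian and Jacobi ensembles. Thus, to leading order, no choice of $A$ and $B$ fluctuates more than these ensembles do.

Our proof borrows two ideas. Building a Haar matrix one column at a time to study its characteristic polynomial is the approach of Bourgade, Hughes, Nikeghbali and Yor \cite{bhny08}. Following a resolvent along a characteristic curve is familiar from Dyson Brownian motion \cite{hl19,vsw19}. The interplay of M\"obius maps with free convolution also appears in the work of Perales and Yang \cite{py25} on polar derivatives.

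\subsection{Free convolution}
Let $\hh$ be the open upper half plane, and write $G_\mu(z)=\int(z-t)^{-1}\mu(dt)$. We shall use two published facts, both valid for arbitrary probability measures on $\rr$.

The first is subordination \cite{bia98,bb07}. There are analytic maps $\omega_1,\omega_2:\hh\to\hh$, with $\omega_j(iy)/iy\to1$ as $y\to\infty$, such that
\begin{equation}\label{subord}
G_{\mu\boxplus\nu}(z)=G_\mu(\omega_1(z))=G_\nu(\omega_2(z))=\frac1{\omega_1(z)+\omega_2(z)-z}.
\end{equation}
The second is the following inequality of Bercovici and Voiculescu \cite[Proposition 4.13]{bv93} for the Kolmogorov distance $d_\infty$:
\begin{equation}\label{contraction}
d_\infty(\mu\boxplus\nu,\mu'\boxplus\nu')\le d_\infty(\mu,\mu')+d_\infty(\nu,\nu').
\end{equation}

\section{Theory: a martingale for the argument of a determinant}\label{theory}
The following notation is fixed in this section.
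\begin{itemize}
\item $K$ is an integer with $K_0\le K<n$, where $K_0$ is a large universal constant, and $\Lambda=\log(n/K)$.
\item $W$ is a deterministic unitary matrix of order $n$.
\item $b_1=\dots=b_K=0$, while $b_{K+1},\dots,b_n$ lie on the unit circle and are not eigenvalues of $W$. We put $\omega_k=(b_1+\dots+b_k)/k$.
\item For a matrix $T$ with $\|T\|\le1$ and $W-T$ invertible, $L(T)=\tr\log(I-W^*T)$, with the principal logarithm. This is a continuous function of $T$.
\end{itemize}

\begin{thm}\label{tool}
Suppose that $\tr(W-\omega_n)^{-1}=0$. Then there is a real random variable $M$ of mean zero such that
\begin{equation}\label{mgf}
\log\ee e^{\theta M}\le\frac{\theta^2(\Lambda+C)}{4(1-C|\theta|/K)}\qquad\text{for }|\theta|<K/C,
\end{equation}
and
\[
\pp\bigl\{|\im L(U\diag(b)U^*)-\im L(\omega_nI)-M|>CK\bigr\}\le C(1+\Lambda)e^{-cK^2}.
\]
\end{thm}

\noindent{\bf Remarks.} We shall reveal the columns of $U$ one at a time, and evaluate $L$ at the conditional expectation of $U\diag(b)U^*$. The resulting process is nearly a martingale as long as a certain trace stays small, and the hypothesis says that this trace starts at zero. The $K$ zeros among the $b_j$ keep $\omega_k$ away from the unit circle, and this is what replaces a regularity assumption. The key estimate is that the noise in the trace is controlled by the rate at which the trace is damped.

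\subsection{Two exponential inequalities}
Recall that if $\log\ee e^{\theta X}\le\theta^2v/(2-2a|\theta|)$ for $|\theta|<1/a$, then
\begin{equation}\label{bernstein}
\pp\{|X|\ge u\}\le2\exp\bigl(-u^2/(2v+2au)\bigr).
\end{equation}

\begin{lmm}\label{simplex}
Let $(w_1,\dots,w_k)$ be uniform on the simplex, and let $X=\sum_j(kw_j-1)c_j$ with $c_j\in\mathbb C$. Then $\ee X=0$ and $(k+1)\ee X^2=k\sum c_j^2-(\sum c_j)^2$. If the $c_j$ are real and $a=\max|c_j|$, then
\[
\log\ee e^{\theta X}\le\frac{\theta^2\sum c_j^2}{2(1-a|\theta|)}\qquad\text{for }|\theta|<1/a.
\]
\end{lmm}
\noindent{\bf Proof.} The moments follow from $\ee w_iw_j=(1+\delta_{ij})/(k(k+1))$. Write $w_j=E_j/\sum_i E_i$ with independent standard exponentials $E_j$. The sum $\sum E_i$ is independent of $w$, so $X=\ee(\sum(E_j-1)c_j\mid w)$. Now use Jensen's inequality and $-t-\log(1-t)\le t^2/(2-2|t|)$. \hfill$\Box$

\begin{lmm}\label{damped}
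Let $\zeta_0=0$ and $\zeta_j=\rho_j\zeta_{j-1}+\eta_j$ be a finite complex sequence adapted to a filtration $(\mathcal G_j)$. Suppose that $\rho_j$ and $g_j,g_j'\ge0$ are predictable, with $|\rho_j|\le1-g_j$, $\sum g_j\le G$ and $\sum g_j'\le1$, where $G$ is a constant. Suppose that for some constants $\theta,a>0$,
\[
\log\ee(e^{\re(\lambda\eta_j)}\mid\mathcal G_{j-1})\le a(g_j+g_j')\qquad\text{for all complex $\lambda$ with }|\lambda|=\theta.
\]
Then $\pp\{\max_j|\zeta_j|\ge u\}\le3(1+G)e^{2a-\theta u/2}$.
\end{lmm}
\noindent{\bf Proof.} Let $J(\zeta)$ be the average of $e^{\re(\lambda\zeta)}$ over the circle $|\lambda|=\theta$. It is an increasing function of $|\zeta|$, and $J(\zeta)\ge\frac13e^{\theta|\zeta|/2}$. By convexity of the exponential,
\[
\ee(J(\zeta_j)\mid\mathcal G_{j-1})\le e^{ag_j'}e^{ag_j}J((1-g_j)\zeta_{j-1})\le e^{ag_j'}\bigl(J(\zeta_{j-1})+g_je^a\bigr).
\]
Hence $\exp(-a\sum_{i\le j}g_i')J(\zeta_j)+e^a(G-\sum_{i\le j}g_i)$ is a nonnegative supermartingale starting at $1+e^aG$. The maximal inequality finishes the proof. \hfill$\Box$

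\subsection{Revealing the columns}
For $k>K$, define
\[
h_k=b_k-\omega_k,\qquad d_k=k(1-|\omega_k|^2),\qquad s_k=1-d_{k-1}/d_k,
\]
with $d_K=K$. Permuting the $b_j$ amounts to permuting the columns of $U$, so we may choose their order. The average of $\re(\bar\omega_kb_j)$ over $K<j\le k$ is at least $|\omega_k|^2$. Choosing $b_n,b_{n-1},\dots$ in turn, we can therefore arrange that $\re(\bar\omega_kb_k)\ge|\omega_k|^2$, that is, $|h_k|^2\le1-|\omega_k|^2$.

Since $\omega_{k-1}=\omega_k-h_k/(k-1)$ and $|b_k|=1$, we have $d_k-d_{k-1}=\frac k{k-1}|h_k|^2$. Thus
\begin{equation}\label{basic}
K\le d_k\le k,\qquad \frac{d_k}{2k}\le1-|\omega_k|\le|h_k|\le1,\qquad s_k=\frac{k}{k-1}\frac{|h_k|^2}{d_k}\le\frac2k .
\end{equation}
Comparison with an integral gives
\begin{equation}\label{sums}
\sum_{k>K}s_k\le\Lambda,\qquad\sum_{k>K}s_kd_k^{-\alpha}\le\alpha^{-1}K^{-\alpha}\quad(\alpha>0).
\end{equation}

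Let $u_1,\dots,u_n$ be the columns of $U$. For $K\le k\le n$, let $\mf_k=\sigma(u_{k+1},\dots,u_n)$, and let $\ee_k$ denote conditional expectation given $\mf_k$. Note that time runs from $k=n$ down to $k=K$. Let $P_k$ be the projection onto $V_k=\{u_{k+1},\dots,u_n\}^\perp$, and put $T_k=\sum_{j>k}b_ju_ju_j^*$.

The compression of $W-T_k$ to $V_k^\perp$ is almost surely invertible, because its determinant is real analytic in $U$ and is nonzero when $U$ diagonalizes $W$. Let $W_k$ be the Schur complement of this block in $W-T_k$. It is an $\mf_k$-measurable operator on $V_k$. For $v\in V_k$ there is $v'\in V_k^\perp$ with $W(v+v')=W_kv+T_kv'$. Comparing norms shows that \emph{$W_k$ is unitary}. For every operator $S$ on $V_k$,
\begin{equation}\label{schur}
\det(W-T_k-SP_k)=(\text{a nonzero factor not depending on $S$})\times\det(W_k-S).
\end{equation}
So $f_k(x)=L(T_k+xP_k)$ is analytic in $|x|<1$, with $f_k'(x)=-\tr(W_k-x)^{-1}$.

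Let $a_1,\dots,a_k$ be the eigenvalues of $W_k$, and let $w_j$ be the squared moduli of the coordinates of $u_k$ in an eigenbasis. Given $\mf_k$, the vector $w$ is uniform on the simplex. Apply \eqref{schur} with $S=x+t(b_k-x)u_ku_k^*$ for $0\le t\le1$. The determinant is affine in $t$ and does not vanish, so
\begin{equation}\label{increment}
f_{k-1}(x)-f_k(x)=\log\sum_{j=1}^kw_j\frac{a_j-b_k}{a_j-x},
\end{equation}
with the principal logarithm. In particular, the imaginary part lies in $(-\pi,\pi)$.

Finally, let $\varphi_k(z)=f_k(\omega_k+z/k)$, which is analytic in $|z|<d_k/2$, and define
\[
m_k=-\varphi_k'(0)=\frac1k\sum_j\frac1{a_j-\omega_k},\qquad
\psi_k=-\varphi_k''(0)=\frac1{k^2}\sum_j\frac1{(a_j-\omega_k)^2},
\]
\[
Z_k=d_km_k,\qquad Y_k=d_k\psi_k,\qquad\sigma_k=|m_k|+1/d_k.
\]
We have $\varphi_n(0)=L(\omega_nI)$ and $\varphi_K(0)=L(U\diag(b)U^*)$. The hypothesis of Theorem \ref{tool} is that $Z_n=0$. The identity $(1-|\omega|^2)/|a-\omega|^2=1+2\re(\omega/(a-\omega))$ for $|a|=1$ gives
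\begin{equation}\label{ward}
\frac1{k^2}\sum_j\frac1{|a_j-\omega_k|^2}=\frac{1+2\re(\omega_km_k)}{d_k}.
\end{equation}
In particular, $|Y_n|\le1$.

\subsection{A single step}
In the next lemma and its proof we omit the subscript $k$ where no confusion can arise.

\begin{lmm}\label{step}
Let $K<k\le n$. On the event $|m_k|\le1/100$, we have
\begin{align*}
\im\varphi_{k-1}(0)&=\im\varphi_k(0)+r+D+R,\\
Z_{k-1}&=\rho Z_k+r'+\eta,\\
Y_{k-1}&=\rho Y_k+r''+\eta'/d_{k-1}.
\end{align*}
Here $\rho,r,r',r''$ are $\mf_k$-measurable, and $D,R,\eta,\eta'$ are $\mf_{k-1}$-measurable with conditional mean zero. Moreover:
\begin{itemize}
\item[(a)] $|\rho|=1-\gamma$, where $0\le\gamma\le Cs$ and $\gamma\le s+\gamma|Y_k|+Cs\sigma$.
\item[(b)] $|r|+|r'|\le Cs(d|m|^2+d^{-1/4})$ and $|r''|\le Cs\sigma$.
\item[(c)] There is an $\mf_k$-measurable $v\in[0,\gamma/2+Cs\sigma]$ such that, for real $|\theta|\le cd$,
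\[
\log\ee_ke^{\theta D}\le\frac{\theta^2v}{2(1-C|\theta|/d)},\qquad\log\ee_ke^{\theta R}\le C\theta^2s/d.
\]
\item[(d)] For complex $|\theta|\le cd$,
\[
\log\ee_ke^{\re(\theta\eta)}\le C|\theta|^2(\gamma+s/d),\qquad\log\ee_ke^{\re(\theta\eta')}\le C|\theta|^2s.
\]
\end{itemize}
\end{lmm}

\noindent{\bf Proof.} We shall study $\Delta(z)=\varphi_{k-1}(z)-\varphi_k(z)$ on the disc $|z|\le d/100$, using \eqref{basic} without mention.
\medskip

\noindent\emph{Step 1: An exact formula.} Put
\[
x=\omega+\frac zk,\qquad x'=\omega_{k-1}+\frac z{k-1}=x-\frac{b-x}{k-1}.
\]
Since $|z|/k\le(1-|\omega|)/50$, the numbers $|b-x|$ and $|a_j-x|$ are within two percent of $|h|$ and $|a_j-\omega|$. Define the following analytic functions of $z$:
\[
\varepsilon_j=\frac{b-x}{(k-1)(a_j-x)},\quad e_j=\frac{\varepsilon_j}{1+\varepsilon_j},\quad y=\sum_j\varepsilon_j,\quad p=\sum_j\varepsilon_j^2,\quad m(z)=\frac1k\sum_j\frac1{a_j-x}.
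\]
Then $y=\frac k{k-1}(b-x)m(z)$, and \eqref{ward} gives
\begin{equation}\label{sizes}
|\varepsilon_j|\le\frac{C|h|}d,\qquad\sum_j|\varepsilon_j|^2\le Cs,\qquad|m(z)-m|\le\frac{2|z|}d,\qquad|y|\le2|h||m(z)|\le\frac1{10}.
\end{equation}
Note that $a_j-x'=(a_j-x)(1+\varepsilon_j)$ and
\[
\xi_j:=\frac{a_j-b}{a_j-x'}=1-ke_j.
\]
The average of the $\xi_j$ is
\[
Q=1-\sum_je_j=1-y+p+O(s/d),
\]
so $|Q-1|\le1/5$ when $K_0$ is large. We have $\sum w_j\xi_j=Q(1+X)$, where
\[
X=\sum_j(kw_j-1)c_j,\qquad c_j=-e_j/Q.
\]
By \eqref{increment}, applied at $x'$,
\begin{equation}\label{delta}
\Delta=\sum_j\log(1+\varepsilon_j)+\log Q+X+\mathcal E,\qquad\mathcal E:=\log\Bigl(\sum_jw_j\xi_j\Bigr)-\log Q-X.
\end{equation}
If $|X|\le1/2$ then $\mathcal E=\log(1+X)-X$, and in any case $|\im\mathcal E|\le2\pi+|X|$. Hence
\begin{equation}\label{taylor}
|\im\mathcal E|\le C\min(|X|,|X|^2),\qquad|\im(\mathcal E+X^2/2)|\le C|X|^3.
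\end{equation}

\noindent\emph{Step 2: The conditional mean.} By \eqref{sizes}, Lemma \ref{simplex} and \eqref{bernstein},
\[
\pp\{|X|\ge|h|t\mid\mf_k\}\le4e^{-cd\min(t,t^2)}.
\]
Therefore $\ee_k|X|^3\le Csd^{-1/2}$. Let $\|\cdot\|_*$ be the subexponential Orlicz norm under the conditional law. By \eqref{taylor} and $|h|\le1$, the harmonic function $R(z):=\im\mathcal E-\ee_k\im\mathcal E$ satisfies
\begin{equation}\label{orlicz}
\|R(z)\|_*\le C|h|/d.
\end{equation}
Next, using $|y|^2/k\le Cs|m(z)|^2$ in the third line,
\begin{align*}
\sum_j\log(1+\varepsilon_j)&=y-p/2+O(s/d),\\
\log Q&=\log(1-y)+\frac p{1-y}+O(s/d),\\
\ee_kX^2&=\frac p{(1-y)^2}+O(s/d+s|m(z)|^2).
\end{align*}
On substituting these into \eqref{delta} and \eqref{taylor}, the terms containing $p$ add up to
\[
p\Bigl(-\frac12+\frac1{1-y}-\frac1{2(1-y)^2}\Bigr)=-\frac{py^2}{2(1-y)^2}=O(s|m(z)|^2).
\]
Writing $\Phi=y+\log(1-y)$, we conclude that
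\begin{equation}\label{decomp}
\im\Delta=\im\Phi+\im X+R(z)+\chi(z),\qquad|\chi(z)|\le Cs(|m(z)|^2+d^{-1/2}),
\end{equation}
where $\chi$ is harmonic and $\mf_k$-measurable.

Take $D=\im X(0)$, $R=R(0)$ and $r=\im\Phi(0)+\chi(0)$. The bound on $r$ follows from $|\Phi(0)|\le C|h|^2|m|^2\le Csd|m|^2$. A centered variable of norm $\|\cdot\|_*\le a$ has logarithmic moment generating function at most $C\theta^2a^2$ for $|\theta|\le c/a$, so \eqref{orlicz} gives the bound on $R$.

Define
\[
\gamma=2\sum_j(\im e_j(0))^2,\qquad v=\sum_j(\im c_j(0))^2.
\]
Since $Q(0)=1+O(\sigma)$, we have $v=\gamma/2+O(s\sigma)$, and Lemma \ref{simplex} completes (c). Also, by \eqref{ward},
\begin{equation}\label{gamma}
\gamma=\sum_j|e_j(0)|^2-\re\sum_je_j(0)^2=s-\re(h^2\psi)+O(s\sigma).
\end{equation}
As $|h^2\psi|\le s|Y_k|$, we get $\gamma\le s+s|Y_k|+Cs\sigma$. Considering the cases $\gamma\le s$ and $\gamma>s$ gives the inequalities in (a).
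\medskip

\noindent\emph{Step 3: The drift of the derivatives.} For $l\ge1$, the $l$th derivative at $0$ of an analytic function is the average of its imaginary part over the circle $|z|=q$ against a kernel of modulus $2\,l!\,q^{-l}$. Hence \eqref{decomp} gives, for $l=1,2$,
\[
\Delta^{(l)}(0)=\Phi^{(l)}(0)+X^{(l)}(0)+R_l+\chi_l,
\]
where $R_l$ is centered and $\chi_l$ is $\mf_k$-measurable. Taking $q=d/100$ shows that
\[
\|d^lR_l\|_*\le C|h|/d,\qquad|\chi_2|\le Cs/d^2.
\]
Taking $q=d^{3/4}/100$ and using \eqref{sizes} shows that
\[
|d\chi_1|\le Cs(d^{1/4}|m|^2+d^{-1/4}).
\]

At $z=0$ we have $y=hm(1+O(1/d))$ and, since $1/k\le2|h|/d$,
\[
y'=\frac k{k-1}\Bigl(h\psi-\frac mk\Bigr)=h\psi+O(|h|\sigma/d).
\]
Also $|\psi|\le2/d$, and $y''=O(|h|/d^2)$ by Cauchy's estimate. Therefore
\begin{align*}
\Phi'(0)&=-\frac{yy'}{1-y}=-h^2\psi m+O(s|m|\sigma),\\
\Phi''(0)&=-\frac{(y')^2}{(1-y)^2}-\frac{yy''}{1-y}=-h^2\psi^2+O(s\sigma/d).
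\end{align*}
Now $m_{k-1}=m-\Delta'(0)$, $\psi_{k-1}=\psi-\Delta''(0)$ and $d_{k-1}=(1-s)d$. Using $d|m|\sigma\le2d|m|^2+1/d$, we obtain
\begin{align*}
\ee_kZ_{k-1}&=(1-s)(1+h^2\psi)Z_k+O\bigl(s(d|m|^2+d^{-1/4})\bigr),\\
\ee_kY_{k-1}&=(1-s)(1+h^2\psi)Y_k+O(s\sigma).
\end{align*}
By \eqref{gamma}, the common multiplier has modulus $1-\gamma+O(s\sigma)$. Let $\rho$ have the same argument and modulus exactly $1-\gamma$. The difference is absorbed in the error terms, and this proves (a) and (b).
\medskip

\noindent\emph{Step 4: The noise in the derivatives.} We have
\[
\eta=-d_{k-1}(X'(0)+R_1),\qquad\eta'=-d_{k-1}^2(X''(0)+R_2).
\]
By the Cauchy--Schwarz inequality we may bound the two terms of each separately. The terms $R_l$ contribute $C|\theta|^2s/d$. Cauchy's estimate gives $d^2|c_j''(0)|\le C|\varepsilon_j(0)|$, so the bound for $\eta'$ follows from \eqref{sizes} and Lemma \ref{simplex}.

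For $\eta$ we need to gain the factor $\gamma$ in place of $s$. Let $\nu_j=(1-\bar x'a_j)/(a_j-x')$. Since $|a_j|=|b|=1$, direct computation gives
\[
|\nu_j|=1,\qquad\frac{1-|x'|^2}{a_j-x'}=\bar x'+\nu_j,\qquad\nu_j\bar\xi_j=-\bar b\,\xi_j.
\]
As $\partial\xi_j/\partial x'=\xi_j/(a_j-x')$, it follows that
\begin{equation}\label{key}
(1-|x'|^2)\frac{\partial\xi_j}{\partial x'}=(\bar x'-\bar b)\xi_j+2i\nu_j\im\xi_j.
\end{equation}
We may write $X=\sum_j(kw_j-1)\xi_j/(kQ)$, and at $z=0$ we have $d_{k-1}\partial_z=(1-|x'|^2)\partial_{x'}$. The first term on the right of \eqref{key} cancels when we differentiate the ratio $\xi_j/Q$. Writing $\langle\cdot\rangle$ for the average over $j$, we get
\[
d_{k-1}X'(0)=\sum_j(kw_j-1)\hat c_j,\qquad
\hat c_j=\frac{2i}{kQ}\Bigl(\nu_j\im\xi_j-\frac{\xi_j}Q\langle\nu\im\xi\rangle\Bigr).
\]
Now $\langle(\im\xi)^2\rangle=k\gamma/2$ and $\langle|\xi|^2\rangle\le2+Cks\le C$. Thus $\sum|\hat c_j|^2\le C\gamma$ and $|\hat c_j|\le C(|e_j|+1/k)\le C/d$. Lemma \ref{simplex} completes the proof of (d). \hfill$\Box$

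\subsection{Proof of Theorem \ref{tool}}
Fix a small $\delta\le1/100$. Let $\tau$ be the largest $k$ with $|Z_k|>\delta K$, and let $\tau=K$ if there is none. Call the step from $k$ to $k-1$ \emph{active} if $k>\tau$. This is an $\mf_k$-measurable event, and on it $|m_k|\le\delta K/d_k\le\delta$, so Lemma \ref{step} applies. Below, $\sum^*$ denotes a sum over active steps, and all processes are kept constant during the other steps.

By \eqref{sums},
\begin{equation}\label{errors}
{\sum}^*s_k\sigma_k\le2,\qquad{\sum}^*(|r_k|+|r_k'|)\le C(\delta^2K+1)\le\delta K/2,
\end{equation}
provided that we choose first $\delta$ small and then $K_0$ large. We shall call an event \emph{negligible} if its probability is at most $C(1+\Lambda)e^{-cK^2}$.
\medskip

\noindent\emph{All steps are active.} Let $\zeta_n=0$ and $\zeta_{k-1}=\rho_k\zeta_k+\eta_k$. Since $Z_n=0$ and $|\rho_k|\le1$, \eqref{errors} gives $|Z_k-\zeta_k|\le\delta K/2$ for $k\ge\tau$. So $\tau>K$ implies $|\zeta_\tau|>\delta K/2$. Apply Lemma \ref{damped} with
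\[
g_k=\gamma_k,\qquad g_k'=s_k/d_k,\qquad G=C\Lambda,\qquad a=C\theta^2,
\]
and with $\theta$ a sufficiently small multiple of $K$. This shows that $\{\tau>K\}$ is negligible.
\medskip

\noindent\emph{The total variance.} Let $\zeta_n'=0$ and $\zeta_{k-1}'=(1-s_k)\rho_k\zeta_k'+\eta_k'$. By Lemma \ref{damped} with $g_k=s_k$ and $g_k'=0$, we have $\max|\zeta_k'|\le K$ outside a negligible event. The sequence $\tilde Y_k=Y_k-\zeta_k'/d_k$ satisfies $\tilde Y_{k-1}=\rho_k\tilde Y_k+r_k''$ during active steps. Hence
\[
\gamma_k|\tilde Y_k|\le|\tilde Y_k|-|\tilde Y_{k-1}|+|r_k''|.
\]
Summing, we find that outside a negligible event
\[
{\sum}^*\gamma_k|Y_k|\le|Y_n|+{\sum}^*|r_k''|+CK\sum s_k/d_k\le C.
\]
Parts (a) and (c) of Lemma \ref{step} now show that $\sum^*v_k\le\Lambda/2+C_0$ outside a negligible event, for a universal $C_0$.
\medskip

\noindent\emph{Conclusion.} Let $M$ be the sum of $D_k$ over the active $k$ for which $\sum_{j\ge k}v_j\le\Lambda/2+C_0$. This condition is $\mf_k$-measurable. So $\ee M=0$, and \eqref{mgf} follows from Lemma \ref{step}(c) by successive conditioning. In the same way,
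\[
\log\ee\exp\Bigl(\theta{\sum}^*R_k\Bigr)\le C\theta^2/K\qquad\text{for }|\theta|\le cK,
\]
so $\{|\sum^*R_k|>K\}$ is negligible. Outside the negligible events found above,
\[
\im\varphi_K(0)-\im\varphi_n(0)-M={\sum}^*(r_k+R_k)=O(K).
\]
This proves the theorem. \hfill$\Box$

\section{Application to random matrices and free probability}\label{application}
Fix $x$, and let $N=nF_H(x)$ and $\bar N=nF(x)$. Let $\alpha_j$ be the eigenvalues of $A_0=A-x$, and let $\beta_j$ be those of $-B$. We may assume that $B$ is diagonal, so that
\[
H-x=A_0-U\diag(\beta)U^*.
\]

It suffices to prove the upper bounds when the $2n$ numbers $\alpha_j,\beta_j$ are distinct. Indeed, we can achieve this by moving the eigenvalues of $A$ and $B$ by at most $\varepsilon$ and replacing $x$ by $x+2\varepsilon$. The new value of $F_H$ lies between the old values $F_H(x)$ and $F_H(x+4\varepsilon)$. The same holds for $F$, as one sees by realizing the two pairs of diagonal matrices in free copies of $\mathbb C^n$. So the new $N-\bar N$ converges to the old one for every $U$ as $\varepsilon\downarrow0$. We assume distinctness in the rest of this section. Then $H-x$ is almost surely invertible, by real analyticity.

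\begin{prop}\label{reduction}
For each $K$ with $K_0\le K<n$, there is a mean zero random variable $M$ satisfying \eqref{mgf} with $\Lambda=\log(n/K)$, such that
\[
\pp\{|\pi(\bar N-N)-M|>CK\}\le C(1+\Lambda)e^{-cK^2}.
\]
\end{prop}

To apply Theorem \ref{tool} we need a suitable Cayley transform
\[
\cay(t)=\frac{t-\lambda}{t-\bar\lambda},\qquad\lambda\in\hh,
\]
and we need to recognize the free convolution in the answer. The next two lemmas do this.

\begin{lmm}\label{cayley}
If $n\ge3$ and $1\le K<n$, there exists $\lambda\in\hh$ such that
\[
\frac1n\sum_{j=1}^n\frac1{\cay(\alpha_j)-\omega}=0,\qquad\text{where }\omega=\frac1n\sum_{j>K}\cay(\beta_j).
\]
\end{lmm}
\noindent{\bf Proof.} The equation is unaffected if $\cay$ is multiplied by a constant of modulus one. So we may map the $2n$ points to the unit circle once and for all, and replace $\cay$ by $\phi_w(\zeta)=(\zeta-w)/(1-\bar w\zeta)$, with $|w|<1$. Let $g(w)$ be the resulting left side. It is continuous, because $|\omega|\le1-K/n$.

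We have $\phi_w(\zeta)+w=\zeta(1-|w|^2)/(1-\bar w\zeta)$. Hence, as $|w|\to1$ and uniformly in $\arg w$, the images of the $2n$ points are $-w+o(1)$, with at most one exception. Put $\omega'=-\omega|w|/w$. If no $\alpha_j$ is exceptional, then $-wg(w)=(1-\omega')^{-1}+o(1)$, whose real part is at least $1/2+o(1)$. If some $\alpha_j$ is exceptional, then $\omega'=1-K/n+o(1)$ and $\re(-wg(w))\ge(n-2)/K+o(1)$. So $g$ has winding number $-1$ on circles of radius close to $1$, and it must vanish inside. \hfill$\Box$

\begin{lmm}\label{freecdf}
Suppose that $\mu$ is not a point mass, that $\nu$ is not finitely supported, and that $z_1,z_2\in\hh$ satisfy $G_\mu(z_1)=G_\nu(z_2)=1/(z_1+z_2)$. Then
\[
\pi(\mu\boxplus\nu)(0,\infty)=\int\arg(z_1-t)\,\mu(dt)+\int\arg(z_2-t)\,\nu(dt)-\arg(z_1+z_2).
\]
\end{lmm}
\noindent{\bf Proof.} The functions $h_\mu(w)=1/G_\mu(w)-w$ and $h_\nu(w)=1/G_\nu(w)-w$ map $\hh$ into $\hh$. The second is not an automorphism, since otherwise $G_\nu$ would be a real rational function. By the Schwarz--Pick lemma, for $z\in\hh\cup\{0\}$ the map
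\[
g_z(w)=z+h_\nu(z+h_\mu(w))
\]
strictly decreases hyperbolic distances, and so has at most one fixed point. For $z\in\hh$ this point is $\omega_1(z)$, by \eqref{subord}. For $z=0$ it is $z_1$, and $|g_0'(z_1)|<1$. The implicit function theorem shows that $\omega_1(z)\to z_1$, and hence $\omega_2(z)\to z_2$, as $z\to0$ in $\hh$. In particular $G_{\mu\boxplus\nu}$ stays bounded, so $\mu\boxplus\nu$ has no atom at $0$.

For $z\in\hh$ we have
\[
\int\arg(z-t)\,d(\mu\boxplus\nu)=\int\arg(\omega_1(z)-t)\,d\mu+\int\arg(\omega_2(z)-t)\,d\nu-\arg(\omega_1(z)+\omega_2(z)-z).
\]
Indeed, by \eqref{subord} each side is the imaginary part of a primitive of $G_{\mu\boxplus\nu}$, and both tend to $\pi/2$ along the imaginary axis at infinity. Now let $z=iy$ with $y\downarrow0$. \hfill$\Box$
\medskip

\noindent{\bf Proof of Proposition \ref{reduction}.} Take $\lambda$ and $\omega$ from Lemma \ref{cayley}. Let $\beta_j'=\lambda$ for $j\le K$, and $\beta_j'=\beta_j$ otherwise. Then $W=\cay(A_0)$ and $b_j=\cay(\beta_j')$ satisfy the hypotheses of Theorem \ref{tool}, with $\omega_n=\omega$. It is therefore enough to show that, almost surely,
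\begin{equation}\label{goal}
|\im L(U\diag(b)U^*)-\im L(\omega I)-\pi(\bar N-N)|\le2\pi K.
\end{equation}

For an invertible matrix $S$ with $(S-S^*)/2i\ge0$, let $\Arg S$ be the sum of the arguments of its eigenvalues, taken in $[0,\pi]$. Consider the matrices $T$ with $(T-T^*)/2i\ge0$ and $T-A_0$ invertible. They form a connected set, on which $\cay(T)$ is a contraction and
\[
I-W^*\cay(T)=(\lambda-\bar\lambda)(A_0-\lambda)^{-1}(A_0-T)(T-\bar\lambda)^{-1}.
\]
Taking determinants and using continuity,
\begin{equation}\label{argid}
\im L(\cay(T))=\Arg(T-A_0)-\Arg(T-\bar\lambda)+\text{a constant not depending on $T$}.
\end{equation}
Define $z_1\in\hh$ by $\cay(z_1)=\omega$, and put $z_2=-\bar\lambda$. Applying \eqref{argid} to $T'=U\diag(\beta')U^*$ and to $z_1I$, we get
\begin{equation}\label{split}
\im L(U\diag(b)U^*)-\im L(\omega I)=\Arg(T'-A_0)-\Psi,
\end{equation}
where
\[
\Psi=\sum_j\arg(z_1-\alpha_j)+\sum_j\arg(z_2+\beta_j')-n\arg(z_1+z_2).
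\]

For $T=U\diag(\beta)U^*$ we have $\Arg(T-A_0)=\pi(n-N)$. Move $\beta_1,\dots,\beta_K$ to $\lambda$, one at a time, along straight segments. The matrix $T-A_0$ stays invertible: a null vector would be orthogonal to the columns $u_j$ whose $\beta_j$ has left the real axis, and so would be a null vector of $H-x$. During each move the determinant travels along a segment that avoids zero, so its argument changes by less than $\pi$. Therefore
\begin{equation}\label{rank}
|\Arg(T'-A_0)-\pi(n-N)|\le\pi K.
\end{equation}

Next let $\mu=\mu_{A_0}$. Obtain $\nu$ from $\mu_B$ by replacing each of the atoms $-\beta_1,\dots,-\beta_K$ by the law of $-\xi$, where $\xi$ has the Cauchy density $\im\lambda/(\pi|t-\lambda|^2)$. By the Poisson formula,
\[
G_\nu(z_2)=\frac1n\sum_j\frac1{z_2+\beta_j'},\qquad\int\arg(z_2-t)\,\nu(dt)=\frac1n\sum_j\arg(z_2+\beta_j').
\]
Since $\cay(t)=1+(\bar\lambda-\lambda)/(t+z_2)$, the relation $\cay(z_1)=\frac1n\sum\cay(\beta_j')$ says that $G_\nu(z_2)=1/(z_1+z_2)$. Also,
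\[
\frac1{\cay(\alpha_j)-\cay(z_1)}=\frac{z_1+z_2}{\lambda-\bar\lambda}\Bigl(1-\frac{z_1+z_2}{z_1-\alpha_j}\Bigr),
\]
so the equation in Lemma \ref{cayley} says that $G_\mu(z_1)=1/(z_1+z_2)$. By Lemma \ref{freecdf}, $\Psi=\pi n(\mu\boxplus\nu)(0,\infty)$. Since $d_\infty(\nu,\mu_B)\le K/n$, inequality \eqref{contraction} gives
\[
|\Psi-\pi(n-\bar N)|\le\pi K.
\]
Together with \eqref{split} and \eqref{rank}, this proves \eqref{goal}. \hfill$\Box$
\medskip

\noindent{\bf Proof of Theorem \ref{main}.} By Proposition \ref{reduction} and \eqref{bernstein}, there is a universal $C_1$ such that for $K_0\le K<n$ and $u>0$,
\begin{equation}\label{twoterm}
\pp\{\pi|N-\bar N|\ge u+C_1K\}\le2\exp\Bigl(-\frac{u^2}{\Lambda+C+Cu/K}\Bigr)+C(1+\Lambda)e^{-cK^2}.
\end{equation}
Put $\kappa=nt$. We may assume that $\kappa\ge\sqrt\ell$, since otherwise the theorem holds trivially with $C\ge e^{\pi^2}$. We shall use \eqref{twoterm} with $u=\pi\kappa-C_1K$.

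Suppose first that $\ell\ge\ell_0$, and take
\[
K=\bigl\lceil C_2(\kappa/\sqrt\ell+\sqrt{\log\ell})\bigr\rceil.
\]
Here $C_2$ and then $\ell_0$ are large universal constants. Since $K\le3C_2\kappa\sqrt{(\log\ell)/\ell}$, we have $K_0\le K<n$ and $C_1K\le\kappa$. Moreover $\Lambda\le\ell+\log\ell$ and $u/K\le\pi\sqrt\ell$. The last term of \eqref{twoterm} is at most $Ce^{-\pi^2\kappa^2/\ell}$, by the choice of $C_2$. In the first term the denominator is at most $\ell+C\sqrt\ell$, while
\[
u^2\ge\pi^2\kappa^2-C\kappa K\ge\pi^2\kappa^2-C\kappa^2/\sqrt\ell-C\sqrt\ell\log\ell.
\]
The ratio is thus at least $\pi^2\kappa^2/(\ell+C\sqrt\ell)-C$, for a larger $C$, as required.

If $\ell<\ell_0$, take $K=\lfloor c_1\kappa\rfloor$ with $c_1=1/(2+C_1)$. If $K<K_0$, then $\kappa$ is bounded and there is nothing to prove. Otherwise $\Lambda$ and $u/K$ are bounded, and \eqref{twoterm} is at most $Ce^{-c\kappa^2}$. This suffices after enlarging $C$. \hfill$\Box$
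\medskip

\noindent{\bf Proof of the upper bounds in Theorem \ref{variance}.} We may assume that $n$ is large. Take $K=\lceil C_3\sqrt{\log\log n}\rceil$, with $C_3$ so large that the exceptional event in Proposition \ref{reduction} has probability at most $C(\log n)^{-2}$. By Theorem \ref{main} and \eqref{mgf}, both $N-\bar N$ and $M$ have $L^4$ norm at most $C\sqrt{\log n}$. H\"older's inequality on the exceptional event gives
\[
\|\pi(\bar N-N)-M\|_2\le CK.
\]
Since $\ee M=0$, and $\ee M^2\le\frac12\log n+C$ by \eqref{mgf}, both upper bounds follow. \hfill$\Box$
\medskip

\noindent{\bf Proof of Corollary \ref{kolm}.} Let $x_j=\inf\{x:F(x)\ge j/n\}$ for $1\le j<n$. By monotonicity,
\[
\|F_H-F\|_\infty\le\frac1n+\max_j\max\bigl\{|F_H(x_j)-F(x_j)|,\ |F_H(x_j-)-F(x_j-)|\bigr\}.
\]
Theorem \ref{main} extends to left limits by Fatou's lemma. Apply it with $\pi nt=\log n+C_4\sqrt{\log n}$. If $C_4$ is large, each of the fewer than $2n$ terms exceeds $t$ with probability at most $Cn^{-1}e^{-\sqrt{\log n}}$. \hfill$\Box$

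\section{Example: Cauchy spectra}\label{example}
We now show that the constants cannot be improved. Take $x=0$, and let $A$ be diagonal with entries
\[
\alpha_j=\tan\bigl(\pi(2j-n-1)/2n\bigr),\qquad1\le j\le n.
\]
Then $\mu_A$ is symmetric, and its Kolmogorov distance from the standard Cauchy law $\mu_0$ is $1/2n$. Let $\cay$ be the Cayley transform with $\lambda=i$, and let $T$ be the random hermitian matrix for which $\cay(T)$ is Haar distributed. Let $\beta_j$ be its eigenvalues, and put $H=A-T$. The law of $T$ is invariant under unitary conjugation. So, conditionally on the $\beta_j$, this is our model with $B=-\diag(\beta)$.

With $W=\cay(A)$, the matrix $W^*\cay(T)$ is Haar distributed. Thus $\Theta=\im L(\cay(T))$ is the argument of the characteristic polynomial of a Haar unitary matrix. Comparing \eqref{argid} at $T$ and at $iI$, and using the symmetry of the $\alpha_j$, we get
\[
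\Theta=\pi(n-N)-\sum_j\arg(\beta_j+i).
\]
Since $G_{\mu_0}(z)=1/(z+i)$, \eqref{subord} shows that $\mu_0\boxplus\mu_B$ is the ordinary convolution $\mu_0*\mu_B$. Its mass on $(0,\infty)$ is $(\pi n)^{-1}\sum\arg(\beta_j+i)$. Hence, by \eqref{contraction},
\begin{equation}\label{cue}
|\pi(\bar N-N)-\Theta|\le\pi.
\end{equation}
The formula of Keating and Snaith \cite{ks00} states that
\[
\ee e^{\theta\Theta}=\prod_{j=1}^n\frac{\Gamma(j)^2}{|\Gamma(j+i\theta/2)|^2}.
\]
By the product formula for the gamma function, for real $|\theta|\le n$ this gives
\begin{equation}\label{ks}
\log\ee e^{\theta\Theta}=\sum_{r=1}^\infty\min(r,n)\log\Bigl(1+\frac{\theta^2}{4r^2}\Bigr)=\frac{\theta^2}4\Bigl(\log\frac n{1+|\theta|}+O(1)\Bigr).
\end{equation}

\noindent{\bf Proof of the lower bound in Theorem \ref{variance}.} By \eqref{ks}, $\ee\Theta^2=\frac12\log n+O(1)$. By \eqref{cue}, there is therefore a deterministic choice of the $\beta_j$ for which
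\[
\|N-\bar N\|_2\ge\sqrt{\log n/2\pi^2}-C.
\]
We have already shown that $|\ee N-\bar N|\le C\sqrt{\log\log n}$, and the result follows. \hfill$\Box$
\medskip

\noindent{\bf Proof of Theorem \ref{sharp}.} Let $\kappa=nt_n$ and $\ell=\log(1/t_n)$. Then $\ell\to\infty$ and $\kappa^2/\ell\to\infty$, so the upper bound follows from Theorem \ref{main}.

For the lower bound, fix $y\ne0$ and put $\theta=y\kappa/\ell$. Considering the cases $\kappa\ge\ell$ and $\kappa<\ell$ separately, we find that $\log(n/(1+|\theta|))\sim\ell$. So \eqref{ks} gives
\[
\frac\ell{\kappa^2}\log\ee e^{\theta\Theta}\to\frac{y^2}4.
\]
By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{dz98}, $\Theta/\kappa$ satisfies a large deviation principle with speed $\kappa^2/\ell$ and rate function $u\mapsto u^2$, as in \cite{hko01}. Consequently
\[
\pp\{\Theta\ge\pi\kappa+\pi\}=\exp\bigl(-(1+o(1))\pi^2\kappa^2/\ell\bigr).
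\]
By \eqref{cue}, this is a lower bound for $\pp\{|N-\bar N|\ge\kappa\}$ averaged over the $\beta_j$, and hence for the supremum. \hfill$\Box$

\end{document}
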